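\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.5in,8.4in}, top=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{{\cal A}}
\newcommand{\F}{{\cal F}}

\begin{document}

\title{A $2^{O(k)}n$ algorithm for subgraph isomorphism\\ in sparse graph families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present a deterministic algorithm that finds a copy of an arbitrary $k$-vertex pattern in an $n$-vertex graph in $2^{O(k)}n$ time, whenever the graph belongs to a family of polynomial expansion. This includes all proper minor-closed families, where such a bound was known only for special patterns such as forests and cycles.
We also determine how far the bound extends. It holds for graphs of expansion $f$ if $\sum_r \log f(r)/r^2$ converges. If the series diverges then, under mild conditions on $f$, even $2^{O(k)}n^{O(1)}$ time is impossible unless ${\rm FPT}={\rm W[1]}$.
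For cycles the bound holds up to exponential expansion. For graphs excluding a topological minor it holds for all patterns, after polynomial time preprocessing.
\end{abstract}

\section{Introduction}

We consider finite graphs without loops or parallel edges. They may be directed, in which case paths, connectivity and minors refer to the underlying undirected graph. Logarithms are to base $2$, and running times are for the word RAM.
A {\em copy} of a pattern $P$ in a graph $G$ is an injective map $V(P) \to V(G)$ that takes edges to edges, preserving their directions. The {\em subgraph isomorphism} problem asks for such a copy. We always write $k=|V(P)|$ and $n=|V(G)|$.

A graph $H$ is a {\em depth-$r$ minor} of $G$ if it is obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $r$, called {\em branch sets}. The maximum of $|E(H)|/|V(H)|$ over these minors is denoted by $\nabla_r(G)$. For a nondecreasing integer function $f \ge 2$, we say that $G$ has {\em expansion} $f$ if $\nabla_r(G) \le f(r)$ for all $r \ge 0$. Proper minor-closed families have constant expansion. A subgraph-closed family has polynomial expansion exactly when its graphs have balanced separators of size $O(n^{1-\delta})$ for some $\delta>0$ \cite{DN}.

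Ne\v{s}et\v{r}il and Ossona de Mendez \cite{NO} showed that for each fixed $f$ and $k$, subgraph isomorphism takes linear time in graphs of expansion $f$. Their dependence on $k$ is super-exponential. The bound $2^{O(k)}n$ is known in two main settings. Dorn \cite{Dorn} and Bonsma \cite{Bonsma} obtained it for all patterns in planar graphs and in graphs of bounded genus. Yuster \cite{Yuster} obtained it for cycles in all proper minor-closed families, using randomization; the deterministic version takes $2^{O(k)}n\log n$ time.
Here we obtain it deterministically, for all patterns, and well beyond minor-closed families.

\begin{theorem}\label{t:main}
There is a deterministic algorithm that, given $P$ and $G$, finds a copy of $P$ in $G$ or determines that there is none, in time
$$
\left(\prod_{j=0}^{\lceil \log k\rceil}\bigl(2+\nabla_{2^j}(G)\bigr)^{2^{-j}}\right)^{O(k)} n\;.
$$
In particular, the running time is $2^{O(k)}n$ in graphs of expansion $f$ whenever
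\begin{equation}\label{e:series}
\sum_{r \ge 1}\frac{\log f(r)}{r^2} < \infty\;.
\end{equation}
\end{theorem}

The second statement follows from the first since, for nondecreasing $f$, condition (\ref{e:series}) is equivalent to the convergence of $\sum_j 2^{-j}\log f(2^j)$. The condition turns out to be the exact boundary, even if linear time is not required.

\begin{theorem}\label{t:lower}
Let $f$ be nondecreasing and computable, with $f(r) \ge 64(r+1)^2$. If (\ref{e:series}) fails, then subgraph isomorphism in undirected graphs of expansion $f$ cannot be solved in $2^{O(k)}n^{O(1)}$ time, unless ${\rm FPT}={\rm W[1]}$.
\end{theorem}

So expansion of order $2^{r/\log^{1+\epsilon} r}$ allows a $2^{O(k)}n$ algorithm, while expansion of order $2^{r/\log r}$ does not. The method reaches further in two cases.

\begin{theorem}\label{t:cycle}
A directed or undirected $k$-cycle in $G$, if there is one, can be found deterministically in $2^{O(k)}(2+\nabla_{2k}(G))^{O(1)}n$ time. This is $2^{O(k)}n$ in graphs of expansion $2^{O(r)}$.
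\end{theorem}

\begin{theorem}\label{t:top}
For each fixed graph $H$, subgraph isomorphism in graphs that contain no subdivision of $H$ can be solved deterministically in $2^{O(k)}n+n^{O(1)}$ time.
\end{theorem}

In a minor-closed family of degeneracy $d$, Theorem \ref{t:cycle} gives $2^{O(k)}d^{O(1)}n$ time. The base of the exponential is thus an absolute constant, whereas in \cite{Yuster} it is linear in $d$. We do not know whether the term $n^{O(1)}$ in Theorem \ref{t:top} can be removed.

Section 2 outlines the algorithm. Section 3 contains the combinatorial lemmas, and Section 4 uses them to prove Theorems \ref{t:main} and \ref{t:cycle}. Theorem \ref{t:top} is proved in Section 5 and Theorem \ref{t:lower} in Section 6.

\subsection{Related work}

Alon, Yuster and Zwick \cite{AYZ} gave randomized algorithms that run, in minor-closed families, in $2^{O(k)}n$ time for forests and in $k^{O(k)}n$ time for cycles. Eppstein \cite{Eppstein} handled all patterns in planar graphs in $k^{O(k)}n$ time. Centered colorings with polynomially many colors lead to $k^{O(k)}n^{O(1)}$ time for all patterns in minor-closed families \cite{PS}, and such colorings also exist when a topological minor is excluded \cite{DFMS}. We are not aware of a previously published $2^{O(k)}n^{O(1)}$ bound for all patterns in families of polynomial expansion, or in families excluding a topological minor.

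Another line of work obtains sub-exponential dependence on $k$ at the price of a polynomial dependence on $n$. It includes the results of Fomin et al.\ \cite{FLMPPS} for apex-minor-free graphs and of Nederlof \cite{Nederlof} for planar graphs. Recently Marx, Pilipczuk and Pilipczuk \cite{MPP} extended it to all proper minor-closed families. In particular, they find connected patterns of bounded degree in randomized $2^{\tilde O(\sqrt k)}n^{O(1)}$ time. These bounds are incomparable with ours.

Our algorithm works along a vertex ordering in which each vertex reaches few earlier vertices through later ones. Such orderings define the strong coloring numbers of Kierstead and Yang \cite{KY}, and Reidl and Sullivan \cite{RS} used them to count subgraphs. Van den Heuvel and Kierstead \cite{HK} constructed orderings that serve all path lengths at once, with bounds too large for our purpose. Polynomial bounds on strong coloring numbers are the subject of a question of Joret and Wood, recorded in \cite{ER}. We use such bounds only as a tool. The version we need, for all lengths at once and with a linear time construction, is proved from scratch in Lemma \ref{l:order}.

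\section{Algorithm outline}

\subsection{Outline of the algorithm of \cite{Yuster}}

That algorithm colors the vertices at random, hoping that the cycle is colored periodically. It then uses a degenerate ordering to guess a constant fraction of the cycle edges, and contracts them together with many other edges. The coloring ensures that a suitably colored cycle in the contracted graph can be expanded back. After $O(\log k)$ rounds it remains to find a triangle.

Two features are essential there. A contracted cycle is again a cycle, and the contracted graph is as sparse as the original one. For a general pattern, contraction loses track of where the edges are attached. In a family of growing expansion, it also increases the density.

\subsection{Outline of the new algorithm}

We keep $G$ intact and order its vertices. Consider a copy of $P$ and delete an initial segment of the ordering. The copy breaks into connected {\em pieces}, each attached to some of the deleted vertices. We tabulate all pairs consisting of a piece of $P$ and a feasible image of its neighborhood. An entry is computed from smaller entries by trying each possibility for the earliest vertex of the piece.

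The main issue is the size of the table. Let $L_r(v)$ be the set of vertices before $v$ that $v$ reaches by a path of length at most $r$ through vertices after $v$. If $v$ is the earliest vertex of a piece, then the neighborhood of the piece is mapped into $L_k(v)$. This gives $|L_k(v)|^k$ possibilities, which is $k^{\Omega(k)}$ already in a grid.

We describe the neighborhood more economically. Each of its vertices is specified from the {\em closest} vertex that has a later image, where distance is measured along a tour of the piece. Only $O(k/r)$ vertices can be at distance about $r$ from their closest later vertex. The description therefore takes about $\sum_{r=1,2,4,\ldots}(k/r)\log|L_r|$ bits (Lemma \ref{l:linked}). This is where (\ref{e:series}) comes from. Section 6 shows that a piece can really carry this much information.

It remains to find an ordering in which $|L_r(v)|$ is polynomial in $r$ and $\nabla_r(G)$. We give the vertices levels, with higher levels coming first. As long as some vertex reaches too many vertices, we record the paths responsible and raise the vertices that lie on many recorded paths. Lemma \ref{l:fan} shows that this happens rarely.

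To get linear time, we stop at a level $Z$ that holds a small fraction of the vertices, so that all searches are local. We then keep only $Z$ and a few representatives of each table entry attached to $Z$. This halves the graph without changing the answer, and we repeat.

\section{Fans, orderings and linked maps}

We start with a bound on the number of large path systems that a sparse graph can hold.

\begin{definition}[fan]
An {\em $(r,s)$-fan} consists of $s$ paths of lengths between $1$ and $r$ that start at a common {\em root} and end at distinct vertices. The last vertex of a path is its {\em tip} and the other vertices form its {\em stem}. Given a sequence of fans, the {\em load} of a vertex is the number of their paths whose stems contain it.
\end{definition}

\begin{lemma}\label{l:fan}
Let $D \ge \max\{1,\nabla_r(G)\}$ and $s \ge 80rD$. Suppose that a sequence of $M$ $(r,s)$-fans has all its tips in a set $T$, and that every load is at most $2s$. Then $M \le 3000rD^2|T|/s$.
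\end{lemma}
\begin{proof}
We build a depth-$r$ minor by random sampling, in the manner of Clarkson and Shor \cite{CS}. Let $p=10D/s$ and $q=1/(3000rD^2)$. A {\em link} is an unordered pair of paths of the same fan, and its {\em ends} are their two tips. A link has at most $2r+1$ vertices. Put each vertex of $T$ in a set $A$ with probability $p$, and mark each link with probability $q$, all independently. A link is {\em live} if it is marked and its ends are in $A$. The expected number of live links is
$$
\mu=M\binom{s}{2}p^2q=\frac{M(1-1/s)}{60r} \ge \frac{M}{75r}\;.
$$
Go over the live links, fan after fan. Accept a link unless one of the following holds.
\begin{enumerate}
\item[(a)] It contains a vertex of $A$ other than its ends.
\item[(b)] An accepted link has the same two ends.
\item[(c)] One of its paths meets a path of an accepted link, and these two paths have different tips.
\end{enumerate}
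Let $H$ be the graph on $A$ whose edges are the pairs of ends of accepted links.

We claim that $H$ is at all times a depth-$r$ minor of $G$. Consider an accepted link with paths $P_a,P_b$ and tips $a,b$. Let $w$ be the last vertex of $P_b$ that lies on $P_a$. If $w \ne b$, assign to $a$ the segment of $P_a$ from $w$ on, and to $b$ the segment of $P_b$ after $w$. If $w=b$, assign to $a$ the segment of $P_a$ after $b$, and to $b$ only itself. In both cases the two segments are disjoint and adjacent. The branch set of $a \in A$ consists of $a$ and all segments assigned to it, so it has radius at most $r$. The branch sets are disjoint by (a) and (c), which proves the claim.

We now bound the expected number of rejected links. For (a) it is at most $(2r-1)p\mu \le \mu/4$.

For (b), consider a fan with set of tips $W$. Its links have distinct pairs of ends. When its turn comes, $H$ has at most $D|A \cap W|$ edges inside $W$, and the marks of its links are independent of $A$ and of the current $H$. So the expected number of its links rejected by (b) is at most $qDps=1/(300r)$. The sum over all fans is at most $\mu/4$.

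For (c), say that a link $\lambda'$ {\em obstructs} a link $\lambda$ if some path of $\lambda'$ has a stem that meets $\lambda$ and a tip that is not an end of $\lambda$. Suppose that $\lambda$ passes (a) and (b) but is rejected because of $\lambda'$. Let their ends be $a,b$ and $a',b'$, where the path to $a$ meets the path to $a'$ and $a \ne a'$. If $a' \ne b$, then $a'$ does not lie on $\lambda$ by (a), so $\lambda'$ obstructs $\lambda$. If $a'=b$, then $b' \ne a$ by (b), and in the same way $\lambda$ obstructs $\lambda'$. It therefore suffices to count the ordered pairs of live links in which one obstructs the other.

Condition on $\lambda$ being live. At most $2s(2r+1) \le 6rs$ paths have a stem that meets $\lambda$. Fix one whose tip is not an end of $\lambda$. It belongs to $s-1$ links. At most two of them share an end with $\lambda$, and these are live with probability $qp$. The others are live with probability $qp^2$. The expected number of live links obstructing $\lambda$ is thus at most
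$$
6rs\cdot qp(sp+2) = 60rqD(10D+2) \le 720rqD^2 < 1/4\;.
$$
So (c) also accounts for at most $\mu/4$ rejections in expectation. Altogether,
$$
\frac{M}{300r} \le \frac{\mu}{4} \le {\mathbb E}|E(H)| \le D\,{\mathbb E}|A| = \frac{10D^2|T|}{s}\;. \qedhere
$$
\end{proof}

From now until the end of Section 4, let $\rho=2^{\lceil \log k\rceil}$ and $R=\{1,2,4,\ldots,\rho\}$, so that $k \le \rho<2k$. We assume that for each $r \in R$ we are given a power of two $d_r \ge \max\{2,\nabla_r(G)\}$. This assumption is removed at the end of Section 4. Put
$$
d=\max_{r \in R} d_r\;,\qquad B=\sum_{r \in R}\frac{\rho}{r}\log d_r\;,\qquad s_r=48000r^3d_r^2\;,\qquad \xi_r=8r^2s_r^2d_r\;.
$$
Note that $B \ge k$, that $d \le 2^B$, and that $\log \xi_r=O(\log(rd_r))$.

\begin{definition}[lists]
Let $<$ be an ordering of $V(G)$ and let $Z$ be an initial segment of it. The {\em list} $L_r(v)$ consists of all $u<v$ that are joined to $v$ by a path of length at most $r$ whose internal vertices come after $v$ and lie outside $Z$.
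\end{definition}

\begin{lemma}\label{l:order}
Given an integer $m \ge 1$, we can compute in $(2^mkd)^{O(1)}n$ time an ordering of $V(G)$, an initial segment $Z$ with $|Z| \le 4n/2^m$, and the lists $L_r(v)$, so that $|L_r(v)| \le \xi_r$ for all $v \in V(G)$ and $r \in R$.
\end{lemma}
\begin{proof}
The construction has three steps.

{\bf Ball step}.
Let $s=3000 \cdot 2^m\rho^2d_\rho^2$ and start with $Z_0=\emptyset$. The {\em ball} of $u \notin Z_0$ consists of $u$ and the tips of all paths of length at most $\rho$ that start at $u$ and whose stems avoid $Z_0$. Visit each vertex $u$ once. If $u \notin Z_0$ and its ball has more than $s$ vertices, record a $(\rho,s)$-fan with root $u$ whose stems avoid $Z_0$. Then add to $Z_0$ every vertex whose load is now at least $s$; this includes $u$. A visit is a breadth-first search that stops after $s$ new vertices, so it takes $O(s^2)$ time.

A vertex gains load only while its load is below $s$, so all loads are below $2s$. By Lemma \ref{l:fan} with $T=V(G)$, at most $3000\rho d_\rho^2n/s$ fans are recorded. Each adds at most $\rho s$ to the total load. Hence $|Z_0| \le 3000\rho^2d_\rho^2n/s=n/2^m$. Balls only shrink as $Z_0$ grows, so at the end every ball has at most $s$ vertices.

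{\bf Level step}.
Give level $m$ to the vertices of $Z_0$ and level $0$ to the others. Levels will only increase. Let $T_i$ be the current set of vertices of level at least $i$. For $0 \le i<m$ and $r \in R$, a {\em violation of type $(i,r)$} is an $(r,s_r)$-fan whose stems avoid $T_{i+1}$ and whose tips lie in $T_i$. Loads are counted separately for each type.

While there is a violation, record it. If its type is $(i,r)$, raise to level $i+1$ every vertex of its stems whose load of this type is now at least $s_r$. In particular, the root is raised.

As before, loads of type $(i,r)$ stay below $2s_r$. The tips of all recorded fans of this type remain in $T_i$. So at any moment, by Lemma \ref{l:fan}, the number of vertices that have been raised by this type is at most
$$
r \cdot \frac{3000rd_r^2|T_i|}{s_r}=\frac{|T_i|}{16r}\;.
$$
Summing over $r \in R$, at most $|T_i|/8$ vertices have been raised to level $i+1$.
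Let $N_j$ be the number of vertices that have ever had level exactly $j$, and let $\Phi=\sum_j 2^jN_j$. Since $|T_i| \le \sum_{j \ge i}N_j$, we get
$$
\Phi \le n+2^m|Z_0|+\frac18\sum_{i=0}^{m-1}2^{i+1}\sum_{j \ge i}N_j \le 2n+\frac{\Phi}{2}\;.
$$
Thus $\Phi \le 4n$ throughout. The process therefore stops after $O(n)$ raises, and the final set $Z=T_m$ has size at most $4n/2^m$.

To implement the process, keep a queue that initially holds all vertices outside $Z_0$. Whether $u$ is the root of a violation depends only on the levels in its ball, and is tested by one breadth-first search in that ball for each type. For $u,v \notin Z_0$, each lies in the ball of the other or neither does. So when $v$ is raised, it suffices to return to the queue the vertices of its ball that are outside $Z_0$, including $v$. There are $O(sn)$ tests in all, each taking $O(m|R|s^2)$ time.

{\bf Ordering step}.
Order the vertices by decreasing level. Ties outside $Z$ are broken arbitrarily. If $v$ has level $i<m$, then the paths defining $L_r(v)$ have stems avoiding $T_{i+1}$ and tips in $T_i$. As no violation remains, $|L_r(v)|<s_r$. These lists are found by searching the ball of $v$.

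It remains to order $Z$. Let $F_r$ be the graph on $Z$ in which two vertices are adjacent if they are joined in $G$ by a path of length at most $r$ with no internal vertex in $Z$. For $v \in Z$, the list $L_r(v)$ will be the set of its earlier neighbors in $F_r$. We construct $F_r$ from the edges inside $Z$ and one search from each vertex outside $Z$, removing duplicate edges by radix sort.

Fix $A \subseteq Z$ and choose a path for each edge of $F_r[A]$. There is no violation of type $(m-1,r)$. Hence a vertex outside $Z$ reaches fewer than $s_r$ vertices of $Z$ by paths of length at most $r$ with stems outside $Z$, and so it lies on fewer than $s_r^2$ chosen paths. A greedy selection now gives internally disjoint paths that make up at least a $1/(rs_r^2)$ fraction of the chosen ones. They form a depth-$r$ minor on $A$. It follows that $F_r[A]$ has at most $rs_r^2d_r|A|$ edges, so at most $|A|/(4r)$ of its vertices have degree above $\xi_r$.

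Summing over $r \in R$, at least half of the vertices of $A$ have degree at most $\xi_r$ in $F_r[A]$ for every $r$. Starting with $A=Z$, place all such vertices at the end of $A$ and repeat with the rest. The sets $A$ decrease geometrically, so this too takes $(2^mkd)^{O(1)}n$ time.
\end{proof}

The next definition captures the way in which the neighborhood of a piece sits in the ordering.

\begin{definition}[linked map]
Let $X$ be a nonempty set of at most $k$ elements that have distinct {\em positions} in $\{1,\ldots,2k\}$. The distance between two elements is the absolute difference of their positions. Let $r(x,y)$ be the least member of $R$ that is at least the distance between $x$ and $y$, or $\rho$ if there is none. An injective map $\beta:X \to V(G)$ is {\em linked} if
$$
\beta(x)<\beta(y) \quad\Longrightarrow\quad \beta(x) \in L_{r(x,y)}(\beta(y))\;.
$$
Its {\em root} is the element whose image is last.
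\end{definition}

\begin{lemma}\label{l:linked}
Suppose the lists of Lemma \ref{l:order} are given. For $x_0 \in X$ and $v \in V(G)$, we can output in $2^{O(B)}$ time a collection of maps that includes every linked map $\beta$ with root $x_0$ and $\beta(x_0)=v$. If $|X| \le 3$, then $(kd)^{O(1)}$ time suffices.
\end{lemma}
\begin{proof}
Let $\beta$ be such a map. For $x \ne x_0$, let the {\em parent} $\pi(x)$ be a closest element among those whose image is after $\beta(x)$. Call $r(x,\pi(x))$ the {\em scale} of $x$. The parent pointers form a tree rooted at $x_0$.

We bound the number of elements of each scale as in the analysis of greedy online Steiner trees \cite{IW}. Let $x,y$ have the same scale $r \ge 2$, with $\beta(x)<\beta(y)$. Then $y$ was a candidate for $\pi(x)$, so the distance between $x$ and $y$ exceeds $r/2$. Hence at most $4k/r+1 \le 6k/r$ elements have scale $r$. The same bound is trivial for $r=1$.

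For each $x \ne x_0$ in turn, write down three items: the number $\log r$ in unary, where $r$ is the scale of $x$; the parent of $x$, for which there are at most $2r$ candidates; and the index of $\beta(x)$ in $L_r(\beta(\pi(x)))$. This takes $O(\log(rd_r))$ bits. The resulting string determines $\beta$, by working down the tree from $\beta(x_0)=v$. Its length is
$$
O\left(\sum_{r \in R}\frac{k}{r}\log(rd_r)\right)=O(k+B)=O(B)\;.
$$
We try all strings of at most this length and output those that decode to a map.

If $|X| \le 3$, simply try all values in $L_\rho(v)$ for the elements other than $x_0$.
\end{proof}

Finally, we need representative families to keep the pieces of a copy disjoint. Let $\A$ be a family of injective maps from a fixed set of size $p \le k$ to $V(G)$. A subfamily $\A'$ {\em represents} $\A$ if for every $Y \subseteq V(G)$ with $|Y| \le k-p$, whenever the image of some member of $\A$ avoids $Y$, so does the image of some member of $\A'$. This relation is transitive and is preserved under unions. The following lemma is the argument of Lov\'asz \cite{Lovasz}, in the algorithmic form used in \cite{FLPS}.

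\begin{lemma}\label{l:rep}
A subfamily of size at most $2^k$ that represents $\A$ can be found deterministically in $2^{O(k)}|\A|$ time.
\end{lemma}
\begin{proof}
Suppose first that $|\A| \le 2^{k+1}$. Take the at most $k2^{k+1}$ vertices used by $\A$ and add $k$ dummy elements. Assign them distinct columns of a Vandermonde matrix with $k$ rows over a prime field of size $2^{O(k)}$, so that any $k$ of the vectors are independent. Associate with each member of $\A$ the exterior product of the vectors of its image. These products lie in a space of dimension $\binom{k}{p}$. Keep a subfamily whose products form a basis of their span.

Given $Y$, discard its unused vertices and pad it with dummies to size $k-p$. A member avoids $Y$ exactly when the exterior product of its vectors with those of $Y$ is nonzero. This is a linear function of the associated product, so if it is nonzero for some member, it is nonzero for a kept one. A larger family is processed by adding $2^k$ members at a time.
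\end{proof}

\section{The algorithm}

Fix an ordering of $V(G)$ and an initial segment $Z$.

\begin{definition}[piece, realization]
A {\em piece} is a nonempty set $C \subseteq V(P)$ that induces a connected subgraph. Let $N(C)$ be the set of vertices outside $C$ with a neighbor in $C$. An {\em attachment} of $C$ is an injective map $\beta:N(C) \to V(G)$. A {\em realization} of $(C,\beta)$ is an injective map $\phi:C \to V(G) \setminus Z$ such that all values of $\phi$ come after all values of $\beta$, and $\phi \cup \beta$ preserves every edge of $P$ with an end in $C$. It {\em starts at} $(x,v)$ if $v=\phi(x)$ is its earliest value.
\end{definition}

For each piece $C$, fix a spanning tree of $P[C]$ and join each vertex of $N(C)$ to it as a leaf, using an edge of $P$. Call this the {\em tree of $C$}. The position of one of its vertices is the time of the first visit to it in a depth-first tour. Positions are distinct and lie in $\{1,\ldots,2k\}$. The tree path between $x$ and $y$ has length at most $r(x,y)$, and its internal vertices belong to $C$.

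\begin{lemma}\label{l:real}
If a realization $\phi$ of $(C,\beta)$ starts at $(x,v)$, then the extension of $\beta$ by $x \mapsto v$ is linked, with root $x$. Consequently $\beta$ is linked, unless $N(C)=\emptyset$.
\end{lemma}
\begin{proof}
Let $\beta'$ be the extension, and suppose that $\beta'(z)<\beta'(y)$. The tree path from $y$ to $z$ is mapped to a path of length at most $r(z,y)$ in $G$. Its internal vertices are values of $\phi$ other than $\beta'(y)$. They lie outside $Z$, and they come after $\beta'(y)$ since $\beta'(y) \le v$. Hence $\beta'(z) \in L_{r(z,y)}(\beta'(y))$. A restriction of a linked map is linked.
\end{proof}

The table computation is stated for an arbitrary ordering, since it is used again in Section 5.

\begin{lemma}\label{l:table}
Suppose that for every piece $C$, every $x \in C$ and every $v \notin Z$, we can output in time $K$ a collection of {\em candidates} that includes every attachment of $C$ having a realization that starts at $(x,v)$. Then in $2^{O(k)}(Kn+|E(G)|)$ time we can find all pairs $(C,\beta)$ that have a realization, and for each of them a family $\F(C,\beta)$ of size at most $2^k$ that represents all its realizations.
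\end{lemma}
\begin{proof}
We treat the pieces by increasing size. For a piece $C$, go over all $x \in C$, $v \notin Z$ and candidates $\beta$. Discard $\beta$ unless it is injective, all its values precede $v$, and its extension by $x \mapsto v$ preserves the edges between $x$ and $N(C)$.

Let $C_1,\ldots,C_q$ be the components of $P[C]-x$, where possibly $q=0$. We have $x \in N(C_j) \subseteq N(C) \cup \{x\}$, so the extension restricts to an attachment $\beta_j$ of $C_j$. The last value of $\beta_j$ is $v$. Therefore the realizations of $(C,\beta)$ that start at $(x,v)$ are exactly the unions of $x \mapsto v$ with realizations of $(C_1,\beta_1),\ldots,(C_q,\beta_q)$ that have pairwise disjoint images.

Let $\A_0=\{x \mapsto v\}$. For $j=1,\ldots,q$, form all unions of a member of $\A_{j-1}$ and a member of $\F(C_j,\beta_j)$ with disjoint images, and reduce this family to $\A_j$ by Lemma \ref{l:rep}. A missing table entry is read as the empty family.

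By induction, $\A_j$ represents all injective unions of $x \mapsto v$ with realizations of the first $j$ pairs. Indeed, let such a union have $p$ values and avoid $Y$, where $|Y| \le k-p$. First replace its part on $\{x\} \cup C_1 \cup \cdots \cup C_{j-1}$ by a member of $\A_{j-1}$ that avoids $Y$ and the image of $C_j$. Then replace its part on $C_j$ by a member of $\F(C_j,\beta_j)$ that avoids $Y$ and the new first part. In each replacement, the part and the set to be avoided have total size at most $k$, so the replacement exists.

Now group the nonempty families $\A_q$ by $\beta$, take the union of each group, and apply Lemma \ref{l:rep} to get $\F(C,\beta)$.

There are at most $2^k$ pieces, each with at most $kKn$ candidates, and each candidate requires $2^{O(k)}$ work. For a given piece, the grouping and all look-ups of table entries and edges are done in batches, by radix sorting tuples of at most $k$ vertices.
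\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:cycle}]
Let $K$ be the time bound of Lemma \ref{l:linked}. In general $K=2^{O(B)}$. If $P$ is a cycle, then $|N(C)| \le 2$ for every piece, and we take $K=(kd)^{O(1)}$. Let $m$ be the least integer with $2^m \ge 16k^24^kK$. The algorithm works in rounds, each consisting of the following steps. Within a round, $G$ and $n$ refer to the current graph.

{\bf Table step}.
Compute the ordering, the set $Z$ and the lists by Lemma \ref{l:order}. Then compute all families $\F(C,\beta)$ by Lemma \ref{l:table}. The candidates are supplied by Lemma \ref{l:linked} with $X=N(C) \cup \{x\}$, which is valid by Lemma \ref{l:real}.

{\bf Final step}.
This step is performed if $Z=\emptyset$. The realizations of a component of $P$, with the empty attachment, are then all its copies in $G$. Combine the families of the components one at a time, as in the proof of Lemma \ref{l:table}. The resulting family represents all copies of $P$. Output one of its members, or report that there is no copy if it is empty.

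{\bf Shrinking step}.
This step is performed if $Z \ne \emptyset$. Let $U$ consist of $Z$ and the images of all members of $\F(C,\beta)$, over all pairs in which every value of $\beta$ lies in $Z$. This includes the empty attachments. The next round is run on $G[U]$, with its vertices renumbered.

We claim that if $G$ contains a copy $\psi$ of $P$, then so does $G[U]$. Let $C$ be a component of $P-\psi^{-1}(Z)$ and let $\beta$ be the restriction of $\psi$ to $N(C)$. The values of $\beta$ lie in the initial segment $Z$, so the restriction of $\psi$ to $C$ realizes $(C,\beta)$. Replace it by a member of $\F(C,\beta)$ that avoids the other $k-|C|$ vertices of the copy. The result is again a copy. Doing this for each such component in turn moves the copy into $U$.

We next bound $|U|$. By Lemma \ref{l:real}, a nonempty attachment that has a realization is linked. If its values lie in $Z$, there are at most $k$ choices for its root and $|Z|$ choices for the image of the root. So by Lemma \ref{l:linked} each piece contributes at most $kK|Z|$ pairs, and
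$$
|U| \le |Z|+2^k \cdot kK|Z| \cdot 2^k \cdot k \le 2k^24^kK \cdot \frac{4n}{2^m} \le \frac{n}{2}\;.
$$
Passing to a subgraph does not increase $\nabla_r$, so the same numbers $d_r$ serve in all rounds. A round takes $(2^kKd)^{O(1)}n$ time, and the number of vertices at least halves from round to round. The total time is thus $2^{O(B)}n$ in general, and $2^{O(k)}d^{O(1)}n$ for cycles.

{\bf Finding the numbers $d_r$}.
The assumption $d_r \ge \nabla_r(G)$ was used only to bound $|Z|$ and the running time. If the procedure of Lemma \ref{l:order} terminates, its stopping rules ensure $|L_r(v)| \le \xi_r$ in any case. So a run that terminates is correct, whatever numbers it was given.

For $b=1,2,\ldots$, try all sequences $(d_r)$ with $B \le b$, and abort each run after $2^{cb}n$ steps, for a suitable absolute constant $c$. The positive integers $\log d_r$ have sum at most $b$, so there are at most $2^b$ such sequences. A run terminates at the latest when we reach the sequence in which $d_r$ is the least power of two that is at least $\max\{2,\nabla_r(G)\}$. For this sequence,
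$$
B \le 4k\sum_{r \in R}\frac{\log(2+\nabla_r(G))}{r}\;,
$$
which proves Theorem \ref{t:main}. For Theorem \ref{t:cycle}, take all $d_r$ equal to $d=2,4,8,\ldots$, and abort each run after $(2^kd)^cn$ steps.
\end{proof}

\section{Excluded topological minors}

Graphs with no subdivision of $H$ can have exponential expansion, as cubic graphs already do, so Theorem \ref{t:main} does not give $2^{O(k)}n$ time for them. We apply Lemma \ref{l:table} with a different ordering, based on the following theorem. Recall that the {\em torso} of a node of a tree decomposition is the subgraph induced by its bag, with the intersection with each adjacent bag made into a clique.

\begin{theorem}[Grohe and Marx \cite{GM}]\label{t:gm}
For every graph $H$ there is a constant $a$ with the following property. Given a graph with no subdivision of $H$, one can compute in polynomial time a tree decomposition in which adjacent bags share at most $a$ vertices, and each torso either has no $K_a$ minor or has at most $a$ vertices of degree greater than $a$.
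\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:top}]
We may assume that $k \le n$. Root the decomposition. For a node $t$, let $V_t$ be its bag and let $A_t$ be the intersection with the bag of its parent, which is empty at the root. Let $G_t$ be the torso with $A_t$ deleted. The sets $V(G_t)$ partition $V(G)$. Arrange them so that each node comes before its descendants.

If the torso has no $K_a$ minor, order $G_t$ by Lemma \ref{l:order}, with $m$ the least integer such that $2^m>4n$. The initial segment is then empty. Since all minors of $G_t$ have bounded density, the numbers $d_r$ can be taken constant, and $B=O(k)$. In any other torso, put the vertices of degree greater than $a$ first. All this takes $n^{O(1)}$ time.

Let $Z=\emptyset$. Since $G$ has $O(n)$ edges, by Lemma \ref{l:table} and the final step above it suffices to generate candidates in $2^{O(k)}$ time.

Let $\phi$ be a realization of $(C,\beta)$ that starts at $(x,v)$, where $v \in V(G_t)$. The vertices of $A_t$ precede $v$, so the connected set $\phi(C)$ avoids them. Hence $\phi(C)$ and its neighbors lie in the union of the bags of $t$ and its descendants. The vertices of this union outside $V_t$ come after $v$, so all values of $\beta$ lie in $V_t$. Moreover, if a path in this union has both ends in $V_t$, then its vertices in $V_t$ form a path in the torso.

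Guess which vertices of $N(C)$ are mapped into $A_t$, and their images. There are at most $(a+1)^k$ possibilities. Let $X$ consist of $x$ and the remaining vertices of $N(C)$. The tree path between two elements of $X$ is mapped to a path avoiding $A_t$. This gives a path in $G_t$ that is no longer and whose internal vertices lie in $\phi(C)$. There are three cases.

First case: the torso has no $K_a$ minor. As in Lemma \ref{l:real}, the restriction of $\phi \cup \beta$ to $X$ is linked in $G_t$, with root $x$. Lemma \ref{l:linked} gives $2^{O(k)}$ possibilities.

Second case: the torso is of the other kind and $v$ has degree greater than $a$ in it. Then at most $a$ vertices of $G_t$ precede $v$, so there are at most $a^k$ possibilities.

Third case: the torso is of the other kind and $v$ has degree at most $a$ in it. Then so does every vertex of $\phi(C) \cap V_t$. Root the tree of $C$ at $x$, and guess the set $Y$ of its vertices that are mapped into $V(G_t)$. Note that $X \subseteq Y$. Each $y \in Y \setminus \{x\}$ has a nearest proper ancestor in $Y$. This ancestor belongs to $C$, and the two images are adjacent in the torso. Working down from $x$, we get at most $2^ka^k$ possibilities.
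\end{proof}

\section{The lower bound}

The reduction realizes the count in Lemma \ref{l:linked}. A path of length $\ell$ is attached to about $\ell/r$ vertices at each scale $r$, and each of them is chosen among about $\sqrt{f(r/4)}$ options. When (\ref{e:series}) fails, such a path can name one of $N$ objects with $\ell=o(\log N)$.

\begin{proof}[Proof of Theorem \ref{t:lower}]
We reduce from the multicolored clique problem, which is W[1]-hard with parameter $t$ \cite{FHRV}. Its input is a graph $\Gamma$ partitioned into $t \ge 2$ independent sets $V_1,\ldots,V_t$, each of size at most $N \ge 2$. The question is whether $\Gamma$ contains $K_t$.

{\bf Words}.
Define a nondecreasing function $g$ by $g(0)=g(1)=1$ and $g(j)=\lfloor \sqrt{f(2^{j-2})}\rfloor$ for $j \ge 2$. Let
$$
\sigma(J)=\sum_{j<J}2^{-j-1}\log g(j)\;.
$$
Since (\ref{e:series}) fails, $\sigma$ is unbounded. Let $J$ be the least integer with $\sigma(J) \ge t^3$; it is a computable function of $t$. Let $\ell$ be the least multiple of $2^J$ with $t^3\ell \ge \log N$.

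Split the {\em positions} $1,\ldots,t\ell$ into $t$ consecutive blocks of length $\ell$. The {\em rank} of a position $p$ is the largest $j$ such that $2^j$ divides $p$. A position of rank $j$ has an alphabet of size $g(j)$ if $j<J$, and of size $1$ otherwise. For $j<J$, each block has $\ell/2^{j+1}$ positions of rank $j$. So the number of words on a block is $2^{\ell\sigma(J)} \ge N$. Assign to the vertices of $V_a$ distinct words on block $a$.

{\bf The graphs $G$ and $P$}.
The graph $G$ has a {\em hub} for each position and each letter of its alphabet. For each edge $uv$ of $\Gamma$, with $u \in V_a$ and $v \in V_b$, it has a {\em spine}, which is a new path with one vertex at each position $1,\ldots,t\ell$ in order. At each position in block $a$, join the spine vertex to the hub given by the word of $u$. Do the same in block $b$ with the word of $v$. Finally, attach to each spine vertex a triangle using two new vertices, and attach a second such triangle to the first vertex of each spine.

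The pattern $P$ is built in the same way from the complete graph $K_t$, with all alphabets of size $1$. Thus
$$
k \le t\ell+\binom{t}{2}(3t\ell+2) \le 3t^3\ell \le 3\log N+3t^32^J\;.
$$
Both graphs can be constructed in $h(t)N^{O(1)}$ time for a computable $h$.

{\bf Equivalence}.
The spines of the edges of a $K_t$ in $\Gamma$, with their hubs and triangles, form a copy of $P$. Conversely, consider any copy of $P$. The only triangles of $G$ are the attached ones. So the spine vertices are the only vertices of degree at least $3$ that lie in a triangle, and the first vertices of spines are the only ones that lie in two triangles. Hence each spine of $P$ is mapped onto a spine of $G$, position by position, together with its triangles. A hub of $P$ adjacent to a spine vertex must then be mapped to the hub adjacent to the image of that vertex.

It follows that the spine of the pair $\{a,b\}$ is mapped to the spine of an edge between $V_a$ and $V_b$. The $t-1$ spines of the pairs containing $a$ share all their hubs in block $a$. The corresponding edges therefore have the same end in $V_a$. These $t$ ends form a clique.

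{\bf Expansion}.
Order $G$ as follows: first the hubs by nondecreasing rank, then the spines, each by increasing position, and last the vertices added for the triangles. Consider the lists of this ordering with $Z=\emptyset$. Fix $r \ge 0$ and let $r'=4r+1$. We claim that $|L_{r'}(v)| \le f(r)$ for every $v$.

A triangle vertex has a list of size at most $2$. The list of a spine vertex contains only its predecessor and hubs adjacent to the $r'$ spine vertices starting from it, so it has size at most $r'+1$.

Now let $v$ be a hub of position $p$ and rank $j$. A member of $L_{r'}(v)$ is a hub of some position $p'$ and rank $j' \le j$. An edge changes the position by at most one, so $|p-p'| \le r'$. We show that $2^{j'} \le r'$. If $p' \ne p$, this holds because $2^{j'}$ divides $p-p'$. If $p'=p$, then the path from $v$ enters a spine at position $p$ and leaves it to a hub at another position $p''$. That hub is an internal vertex of the path, so it comes after $v$ and has rank at least $j$. Hence $r' \ge |p-p''| \ge 2^j$. We conclude that
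$$
|L_{r'}(v)| \le (2r'+1)\,g(\lfloor \log r'\rfloor) \le (8r+3)\sqrt{f(r)} \le f(r)\;,
$$
as claimed.

The claim implies $\nabla_r(G) \le f(r)$ by the following argument of Norin (see \cite{ER}). In a depth-$r$ minor, take the branch set whose earliest vertex $v$ is latest. For each adjacent branch set, there is a path of length at most $4r+1$ within the two sets from $v$ to the earliest vertex of the other set. The first vertex on this path that precedes $v$ belongs to the other set and to $L_{r'}(v)$. So every depth-$r$ minor has a vertex of degree at most $f(r)$, and hence has density at most $f(r)$.

Thus $G$ has expansion $f$. By the bound on $k$, a $2^{O(k)}n^{O(1)}$ algorithm for such graphs would solve the multicolored clique problem in $h'(t)N^{O(1)}$ time, for a computable $h'$.
\end{proof}

The same reduction shows that the exponent in Theorem \ref{t:main} has the right order beyond the threshold as well. Let $f(r)=64 \cdot 4^{r^c}$ for a positive integer $c$. The theorem gives time $2^{O(E(k))}n$, where $E(k)=k\log k$ if $c=1$ and $E(k)=k^c$ if $c>1$. Here $2^J\sigma(J)=\Theta(E(2^J))$. Choose instead the least $J$ with $2^J\sigma(J) \ge \log N$, and take $\ell=2^J$. Then $n$ is polynomial in $t$ and $N$, and $E(k) \le t^{O(1)}\log N$. So a running time of $2^{E(k)/w(k)}n^{O(1)}$, for any computable nondecreasing unbounded $w$, would again imply ${\rm FPT}={\rm W[1]}$. In particular, for exponential expansion the factor $k^{O(k)}$ is needed for general patterns, although by Theorem \ref{t:cycle} it is not needed for cycles.

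\end{document}
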